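\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Leb}{\operatorname{Leb}}

\title[The typical transformation is disjoint from every smooth system]{The typical measure preserving transformation is disjoint from every piecewise smooth system}
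\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

Ergodic theory studies abstract measure preserving transformations, but takes many of its examples from geometry. How much of the abstract class do these examples reach? We show that the typical transformation has nothing in common with any piecewise smooth map that carries an absolutely continuous invariant probability measure.

Let $\lambda$ be Lebesgue measure on $[0,1]$, and let $\cX$ be the group of invertible $\lambda$-preserving transformations, modulo null sets. We give $\cX$ the \emph{weak topology}, in which $S_n\to S$ if $\lambda(S_nA\,\Delta\,SA)\to0$ for all measurable $A$. The space $\cX$ is Polish, and a property is \emph{typical} if it holds on a residual set. For example, ergodicity and zero entropy are typical. A \emph{joining} of $S\in\cX$ with a probability preserving map $f$ of $(X,\mu)$ is an $S\times f$-invariant measure with marginals $\lambda$ and $\mu$. The two are \emph{disjoint} \cite{Fu} if $\lambda\times\mu$ is their only joining. Disjoint systems have no nontrivial common factor.

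\begin{defin}\label{def:smooth}
A \emph{piecewise smooth system} consists of an open set $U\subset(0,1)^d$, a $C^1$ map $f:U\to\R^d$, and an absolutely continuous probability measure $\mu$ on $U$ with $f_*\mu=\mu$, subject to the following condition. There are $\alpha>0$ and a $\mu$-integrable function $\rho\ge1$ so that, for $\mu$-almost every $x$ and all $y$ with $|y-x|<e^{-\rho(x)}$,
\[
y\in U,\qquad \|Df(y)\|\le e^{\rho(x)},\qquad \|Df(y)-Df(x)\|\le e^{\rho(x)}|y-x|^\alpha .
\]
\end{defin}

The condition is modeled on the one that Katok and Strelcyn \cite{KS} use for billiards. The map need not be invertible or ergodic, and it may have critical points. Examples include interval exchange transformations (IETs), polygon exchanges, and exchanges of countably many intervals $I_j$ with $\sum|I_j|\log(1/|I_j|)<\infty$. Our main result is:

\begin{thm}\label{thm:main}
The set $\{S\in\cX: S\text{ is disjoint from every piecewise smooth system}\}$ is residual.
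\end{thm}

\begin{cor}\label{cor:manifold}
The typical $S\in\cX$ has the following property. If $F$ is a $C^{1+\alpha}$ self-map of a compact manifold, with $\alpha>0$, and $\mu$ is an absolutely continuous $F$-invariant probability measure, then $S$ is disjoint from $(F,\mu)$. In particular, no nontrivial factor of $S$ is a factor of $(F,\mu)$.
\end{cor}

Chaika and Davis \cite{CD} proved that the typical transformation is not isomorphic to an IET. Ryzhikov \cite{Ry} replaced IETs by any $\sigma$-compact family of zero entropy transformations, such as rectangle exchanges, and Ryzhikov and Thouvenot \cite{RT} used the same entropy invariants to prove disjointness results. Del Junco \cite{dJ} showed that a given ergodic transformation is disjoint from a residual set, which depends on that transformation.

For smooth maps, it was long unknown whether even one ergodic transformation of finite entropy lacks a smooth model. A recent preprint of OpenAI \cite{OAI} constructs one, of zero entropy, that is not isomorphic to any $C^\infty$ diffeomorphism of a compact manifold preserving a smooth positive density. Corollary~\ref{cor:manifold} passes from one example to the typical transformation, from non-isomorphism to disjointness, from $C^\infty$ diffeomorphisms to $C^{1+\alpha}$ maps, and from smooth positive densities to all densities. In particular, it settles the realization problem for measures that are merely equivalent to volume \cite[p.~2607]{FW}, a case explicitly left aside in \cite{OAI}.

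Absolute continuity cannot be dropped from Theorem~\ref{thm:main}, since every ergodic $S\in\cX$ of finite entropy is isomorphic to a toral automorphism with some invariant measure \cite{LT}. The integrability of $\rho$ cannot be dropped, since every aperiodic $S$ is isomorphic to an exchange of countably many intervals \cite{AOW}. The range $\alpha>0$ is also optimal:

\begin{thm}\label{thm:C1}
Every ergodic $S\in\cX$ of zero entropy is a factor of a $C^1$ expanding map of the circle that preserves Lebesgue measure.
\end{thm}

This is a version on the circle of a symbolic theorem of Kalikow, Katznelson and Weiss \cite{KKW}. The maps in it are not invertible, and we do not know whether the typical transformation is isomorphic to a volume preserving $C^1$ diffeomorphism.

For IETs we can go beyond disjointness. Two transformations are \emph{spectrally disjoint} if their maximal spectral types on mean zero functions are mutually singular.

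\begin{thm}\label{thm:spectral}
The set $\{S\in\cX: S\text{ is spectrally disjoint from every IET}\}$ is residual.
\end{thm}

Little is known about the spectrum of a general IET; see Berk \cite{Be}, who proves that exchanges of three intervals are spectrally disjoint from mixing transformations. Theorem~\ref{thm:spectral} does not extend to all piecewise smooth systems (Remark~\ref{rem:twist}).

The property behind Theorem~\ref{thm:main} is that, at suitable time scales, a small amount of information makes the past and the future of a smooth system independent up to a bounded factor. An \emph{observed system} $(X,\mu,f,\psi)$ is a measure preserving map $f$ of a standard probability space, together with a measurable function $\psi:X\to[-1,1]$.

\begin{defin}\label{def:split}
An observed system is \emph{$(\beta,\gamma,C)$-split at time $N$} if there are a set $G$ with $\mu(G)\ge1-\beta$, finite measurable partitions $\cW,\cP,\cQ$ of $G$ with $\cP$ and $\cQ$ refining $\cW$, and weights $u:\cP\to[0,1]$ and $v:\cQ\to[0,1]$, so that
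\begin{enumerate}[label=(\alph*)]
\item\label{split:few} $\#\cW\le e^{\gamma N}$;
\item\label{split:osc} $\psi\circ f^t$ varies by at most $\beta$ on each $P\in\cP$ if $0\le t\le N$, and on each $Q\in\cQ$ if $N\le t\le2N$;
\item\label{split:prod} $\sum_Pu(P)\le1$, $\sum_{Q\subset W}v(Q)\le1$ for each $W\in\cW$, and
\[
\mu(P\cap Q)\le C\,u(P)v(Q)\qquad\text{for all }P\in\cP,\ Q\in\cQ .
\]
\end{enumerate}
A family of observed systems is \emph{$\beta$-splitting} if for every $\gamma>0$ there is an integer $m\ge1$ with the following property. If $n_0\ge m$ is even and $n_i=n_{i-1}^3$, then each member of the family is $(\beta,\gamma,m)$-split at one of the times $n_1,\dots,n_m$.
\end{defin}

A \emph{test function} is a dyadic step function $\phi:[0,1]\to[-1,1]$ with rational values and mean zero. There are countably many of them.

\begin{prop}\label{prop:residual}
Let $0<\epsilon<1$, let $\beta=\epsilon^2/16$, and let $\cF$ be a $\beta$-splitting family. Then the typical $S\in\cX$ satisfies $\int\phi\otimes\psi\,d\nu\le7\epsilon$ for every test function $\phi$, every $(X,\mu,f,\psi)\in\cF$, and every joining $\nu$ of $S$ with $f$.
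\end{prop}

\begin{prop}\label{prop:split}
Let $0<\beta<1$. The piecewise smooth systems, observed by Lipschitz functions, form a countable union of $\beta$-splitting families.
\end{prop}

The two basic ideas in these propositions appear in \cite{OAI}. There the past and the future of a smooth system are exchanged inside small cells, using exterior power estimates and a gap between finite time exponents, and this is played against words that obey orthogonality relations over a finite field. We add two things. The first is a proof of splitting based on subadditivity, which tolerates singularities and low regularity and is uniform in the map. The second is a list decoding argument, which rules out any positive correlation and not just an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:residual} and \ref{prop:split}]
For $\epsilon=\frac12,\frac13,\dots$, apply Proposition~\ref{prop:residual} to each of the families given by Proposition~\ref{prop:split}. Let $S$ lie in all of the resulting residual sets, and let $\nu$ be a joining of $S$ with a piecewise smooth system. Then $\int\phi\otimes\psi\,d\nu\le0$ for all test functions $\phi$ and all Lipschitz $\psi$. Replacing $\phi$ by $-\phi$ shows that these integrals vanish, so $\nu=\lambda\times\mu$.
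\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
If the manifold has boundary, first extend $F$ to a neighborhood of it in its double. Cover the manifold by finitely many small balls $B_i=B(p_i,r_i)$ whose closures lie in charts. By Fubini's theorem, we can choose the radii so that the functions $\log|\operatorname{dist}(\cdot,p_i)-r_i|$ are $\mu$-integrable. Let $\Sigma$ be the union of the spheres $\partial B_i$. Use the charts to carry the sets $B_i\setminus\bigcup_{j<i}\overline{B_j}$ to disjoint subsets of $(0,1)^d$, and let $U$ correspond to the points $x$ so that both $x$ and $Fx$ lie in the union of these sets. This is a piecewise smooth system, with
\[
\rho(x)=C+|\log\operatorname{dist}(x,\Sigma)|+|\log\operatorname{dist}(Fx,\Sigma)|
\]
for a large constant $C$.
\end{proof}

\section{Proof of Proposition \ref{prop:residual}}

We will find, in any open subset of $\cX$, a transformation that visibly fails to correlate with the members of $\cF$ within a bounded time. This failure persists under perturbation.

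Let $\cD$ be a partition of $[0,1]$ into dyadic intervals of equal length. The \emph{$\cD$-process} of $S\in\cX$ records the elements of $\cD$ that contain $S^ty$, where $y$ has law $\lambda$. Its finite dimensional distributions depend continuously on $S$. If $\phi$ is constant on the elements of $\cD$, we also regard it as a function on $\cD$.

\begin{lem}\label{lem:open}
Let $\mathcal O\subset\cX$ be open and nonempty, and let $\phi$ be a test function. There are a partition $\cD$ on whose elements $\phi$ is constant, a stationary Markov chain $(\xi_t)$ on $\cD$ with positive transition probabilities and uniform marginal, and $\eta>0$, so that the following holds. If $(Y_t)$ is a stationary process on $\cD$ with uniform marginal, and $(Y_0,Y_1)$ is within $\eta$ of $(\xi_0,\xi_1)$ in total variation, then $Y$ is the $\cD$-process of some $S\in\mathcal O$.
\end{lem}

\begin{proof}
Fix $S_0\in\mathcal O$. If $\cD$ is fine and $\eta$ is small, then $\mathcal O$ contains every $S$ with $|\lambda(I\cap S^{-1}J)-\lambda(I\cap S_0^{-1}J)|\le2\eta$ for all $I,J\in\cD$. Let $(\xi_0,\xi_1)$ equal $(I,J)$ with probability $(1-\eta)\lambda(I\cap S_0^{-1}J)+\eta\lambda(I)\lambda(J)$. Given $Y$, take the product of its shift with the identity on $[0,1]$. The underlying space is nonatomic, so it can be identified with $([0,1],\lambda)$ in such a way that $\{Y_0=I\}$ becomes $I$.
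\end{proof}

The next lemma is a variant of Lindsey's lemma. It says that independent lists of vectors with well spread laws are rarely orthogonal in every position.

\begin{lem}\label{lem:orth}
Let $q$ be prime, $k\ge10$, $V=\F_q^k$, and let $J$ be a finite set. Let $\pi,\pi'$ be measures on $V^J$ of total mass at most $1$, which give each point mass at most $q^{-4k|J|/5}$. Then
\[
(\pi\times\pi')\{(z,z'): z_i\cdot z_i'=0\text{ for all }i\in J\}\le2^{|J|+1}q^{-|J|/2}.
\]
\end{lem}

\begin{proof}
Let $\chi$ be a nontrivial additive character of $\F_q$. The left side is the average over $a\in\F_q^J$ of
\[
\sum_{z,z'}\pi(z)\pi'(z')\prod_{i\in J}\chi(a_i\,z_i\cdot z_i').
\]
Each such sum has modulus at most $1$, and at most $2^{|J|}q^{|J|/2}$ vectors $a$ have fewer than $|J|/2$ nonzero entries. The matrix $(\chi(a_i\,y\cdot y'))_{y,y'\in V}$ has norm $q^{k/2}$ if $a_i\ne0$, and $q^k$ if $a_i=0$. So for every other $a$ the sum has modulus at most
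$q^{3k|J|/4}\|\pi\|_2\|\pi'\|_2\le q^{-k|J|/20}\le q^{-|J|/2}$.
\end{proof}

\begin{lem}\label{lem:test}
Let $\epsilon,\beta,\cF$ be as in Proposition~\ref{prop:residual}, and let $\phi,\cD,\xi,\eta$ be as in Lemma~\ref{lem:open}. There are a process $Y$ as in Lemma~\ref{lem:open} and an integer $T$ with the following property. For every $(X,\mu,f,\psi)\in\cF$ and every coupling of $Y$ with a random point $x$ of law $\mu$,
\[
\min_{0\le t<T}\E\big[\phi(Y_t)\psi(f^tx)\big]<5\epsilon .
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:residual} assuming Lemma~\ref{lem:test}]
Fix $\phi$ and a nonempty open set $\mathcal O$. Consider the $S\in\mathcal O$ whose $\cD$-process on $[0,T)$ is at total variation distance less than $\epsilon$ from $(Y_0,\dots,Y_{T-1})$. They form an open set, which is nonempty by Lemma~\ref{lem:open}. Let $\nu$ be a joining of such an $S$ with a member of $\cF$, and let $(y,x)$ have law $\nu$. We can couple $Y$ with $(y,x)$ so that it agrees on $[0,T)$ with the $\cD$-process of $y$, except with probability $\epsilon$. As $\nu$ is invariant,
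\[
\E[\phi(Y_t)\psi(f^tx)]\ge\int\phi\otimes\psi\,d\nu-2\epsilon\qquad(0\le t<T).
\]
So $\int\phi\otimes\psi\,d\nu\le7\epsilon$. Thus, for each $\phi$, the conclusion holds on a dense open set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
\emph{Constants.} Let $b=\lceil2/\epsilon^2\rceil$, and fix a prime $q$ with $q^{\beta/2}>4b^2$. Let $\xi'$ be an independent copy of $\xi$. Since $\phi(\xi_t)\phi(\xi_t')$ has mean zero, the large deviation bound for finite Markov chains \cite[\S3.1]{DZ} gives $h>0$ so that, for all large $\ell$,
\begin{equation}\label{eq:ld}
\mathbb P\Big(\frac1\ell\sum_{t=0}^{\ell-1}\phi(\xi_t)\phi(\xi'_t)>\frac{\epsilon^2}2\Big)\le e^{-3h\ell}.
\end{equation}
Put $\ell_0=\lceil(\log q)/h\rceil$ and $\gamma=\beta/(20b\ell_0)$, and let $m$ be given by Definition~\ref{def:split}. Choose $k\ge10bm$ so large that $\ell=k\ell_0$ satisfies \eqref{eq:ld}, $e^{-h\ell}\le\epsilon$ and $1/\ell\le\eta$. Last, let $n_0\ge m$ be a large multiple of $2b\ell$, let $n_i=n_{i-1}^3$, and let $T=3n_m$.

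\smallskip
\emph{The process.} Let $V=\F_q^k$ and
\[
\mathcal L=\{pn_i/(b\ell):1\le p<b,\ 1\le i\le m\}.
\]
Let $(Z_j)_{j\in\Z}$ be a stationary process in which, given the past, $Z_j$ is uniform on
\[
\{z\in V: z\cdot Z_{j-l}=0\text{ for all }l\in\mathcal L\}.
\]
It exists because every finite Markov chain has a stationary distribution. These subspaces have codimension at most $k/10$, so for every finite $J\subset\Z$ and every $z\in V^J$,
\begin{equation}\label{eq:spread}
\mathbb P(Z_j=z_j\text{ for all }j\in J)\le q^{-9k|J|/10}.
\end{equation}
Let the \emph{code} $c:V\to\cD^\ell$ be random, with its values independent copies of $(\xi_0,\dots,\xi_{\ell-1})$. Let $\theta$ be uniform on $\{0,\dots,\ell-1\}$, and take $Z,c,\theta$ independent. Define $Y$ by writing the word $c(Z_j)$ on the \emph{block} $\theta+j\ell+[0,\ell)$, for each $j$. Then $Y$ is stationary with uniform marginal, and $(Y_0,Y_1)$ is within $1/\ell$ of $(\xi_0,\xi_1)$.

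Give $\R^\ell$ the inner product $\langle y,y'\rangle=\frac1\ell\sum y_ty'_t$, and let $c_z\in[-1,1]^\ell$ be the result of applying $\phi$ to each letter of $c(z)$. Call the code \emph{good} if $\langle c_z,c_{z'}\rangle\le\epsilon^2/2$ whenever $z\ne z'$. Since $q^k\le e^{h\ell}$, the code is good with probability at least $1-\epsilon$. For a good code and any $y\in[-1,1]^\ell$,
\begin{equation}\label{eq:list}
\#\{z\in V:\langle c_z,y\rangle\ge\epsilon\}\le b .
\end{equation}
Indeed, if this list has $B$ elements, then summing over it gives $(B\epsilon)^2\le\|\sum c_z\|^2\le B+B^2\epsilon^2/2$.

\smallskip
\emph{Correlation gives many pairs of decodable blocks.} Suppose that some member of $\cF$ and some coupling satisfy $\E[\phi(Y_t)\psi(f^tx)]\ge5\epsilon$ for all $0\le t<T$. Extend the coupling to $(Z,c,\theta)$. Choose $N\in\{n_1,\dots,n_m\}$ at which this member is $(\beta,\gamma,m)$-split, and put $M=N/(b\ell)$. For $0\le p<b$ and $0\le i<M$, we write $(p,i)$ for the block with index $j=N/\ell+pM+i$. These blocks tile $\theta+[N,2N)$.

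Call a block a \emph{hit} if the code is good and the average of $\phi(Y_t)\psi(f^tx)$ over the block is at least $2\epsilon$. The expected average over all of our blocks is at least $5\epsilon-2\ell/N\ge4\epsilon$, so the expected proportion of hits is at least $\epsilon$. Let $H_i$ be the number of $p$ so that $(p,i)$ is a hit. By the Cauchy--Schwarz inequality,
\[
\E\,\frac1M\sum_iH_i(H_i-1)\ge b^2\epsilon^2-b\ge b^2\epsilon^2/2 .
\]
So we can fix $p<p'$ for which the proportion of $i$ with both $(p,i)$ and $(p',i)$ hits has expectation at least $\epsilon^2/2=8\beta$. This proportion is at least $4\beta$ with probability at least $4\beta$.

Let $x'=f^{p'M\ell}x$, which has law $\mu$. Let $\mathcal E$ be the event that $x'\in G$ and that there is $J\subset\{0,\dots,M-2\}$, with $|J|=\lceil\beta M\rceil$, so that $(p,i)$ and $(p',i)$ are hits for all $i\in J$. For large $n_0$ we have
\begin{equation}\label{eq:lower}
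\mathbb P(\mathcal E)\ge3\beta .
\end{equation}

\smallskip
\emph{Splitting makes this unlikely.} Measure time along the orbit of $x'$. For $i\le M-2$, the block $(p,i)$ then lies in $[0,N]$, and the block $(p',i)$ lies in $[N,2N]$. Fix a value of $\theta$, a good code, and $J$, and choose a point in each $P\in\cP$. For $i\in J$, the values of $\psi$ along the orbit of this point during the block $(p,i)$ determine a list \eqref{eq:list}, which we order and pad to length $b$. If $x'\in P$ and $(p,i)$ is a hit, then $Z_{(p,i)}$ is on this list, by Definition~\ref{def:split}\ref{split:osc} and because $\beta\le\epsilon$. The same applies to $Q\in\cQ$ and the blocks $(p',i)$.

Now fix also a position in the list for each of the $2|J|$ blocks. This gives nonrandom maps $z:\cP\to V^J$ and $z':\cQ\to V^J$. So $\mathcal E$ is covered by at most $C_12^Mb^{2M}$ events of the form
\begin{equation}\label{eq:event}
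\bigcup_{P,Q}\big\{x'\in P\cap Q,\ \ (Z_{(p,i)})_{i\in J}=z(P),\ \ (Z_{(p',i)})_{i\in J}=z'(Q)\big\},
\end{equation}
where $C_1$, the number of values of $(\theta,c)$, does not depend on $n_0$.

Consider one such event. For $W\in\cW$ put $u(W)=\sum_{P\subset W}u(P)$. We may ignore those $W$ with $u(W)=0$, since they are null. Let $\pi_W$ be the image under $z$ of the weights $u(P)/u(W)$, $P\subset W$. Let $\pi'_W$ be the image under $z'$ of the weights $v(Q)$, $Q\subset W$. Call a point of $V^J$ \emph{heavy} if some $\pi_W$ or $\pi'_W$ gives it mass greater than $q^{-4k|J|/5}$. There are at most $2e^{\gamma N}q^{4k|J|/5}$ heavy points, and $\gamma N=\beta kM/20\le k|J|/20$. By \eqref{eq:spread}, the probability that $(Z_{(p,i)})_{i\in J}$ or $(Z_{(p',i)})_{i\in J}$ is heavy is at most
\[
4e^{\gamma N}q^{-k|J|/10}\le4q^{-k|J|/20}\le4q^{-|J|/2}.
\]
On the rest of \eqref{eq:event}, neither $z(P)$ nor $z'(Q)$ is heavy. They are also orthogonal in every position, because $(p'-p)M\in\mathcal L$. By Definition~\ref{def:split}\ref{split:prod}, and Lemma~\ref{lem:orth} applied to $\pi_W$ and $\pi_W'$ with the heavy points removed, this part has probability at most
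\[
m\sum_Wu(W)\,2^{|J|+1}q^{-|J|/2}\le m\,2^{M+1}q^{-|J|/2}.
\]
Altogether $\mathbb P(\mathcal E)\le C_1(4+2m)(4b^2q^{-\beta/2})^M$. By the choice of $q$, this contradicts \eqref{eq:lower} once $n_0$ exceeds a bound that depends only on the earlier constants.
\end{proof}

\section{Proof of Proposition \ref{prop:split}}

The elements of $\cP$ and $\cQ$ will be thin tubes around orbits, whose volumes are governed by the expansion of the derivative. We begin with three lemmas about this expansion.

For a real $d\times d$ matrix $A$, let $\Lambda A$ be the induced map on the full exterior algebra $\bigoplus_{j=0}^d\Lambda^j\R^d$. Its nonzero entries are minors of $A$, counting the empty minor as $1$. Put
\[
g(A)=\|\Lambda A\|=\prod_{i=1}^d\max(1,s_i(A)),
\]
where the $s_i(A)$ are the singular values. Then $1\le g(BA)\le g(B)g(A)$. If $\|A\|,\|B\|\le R$ and $R\ge1$, then
\begin{equation}\label{eq:lip}
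g(A)\le R^d,\qquad \|\Lambda A-\Lambda B\|\le dR^d\|A-B\|.
\end{equation}
We write $\asymp$ for equality up to a factor that is bounded above and below in terms of $d$.

\begin{lem}\label{lem:middle}
For all $A,B$ and all $y\in\R^d$, we have
$\displaystyle |Ay|\le\frac{g(B)g(A)}{g(BA)}\big(|y|+|BAy|\big)$.
\end{lem}

\begin{proof}
Assume $Ay\ne0$, and let $e=Ay/|Ay|$. For a unit vector $\omega$ in the exterior algebra, write $(\Lambda A)\omega=e\wedge\omega_1+\omega_2$, with $\omega_1,\omega_2$ in the exterior algebra of $e^\perp$. Then $|\omega_1|\le g(A)$, and
\[
|\omega_2|=|e\wedge(\Lambda A)\omega|=\frac{|(\Lambda A)(y\wedge\omega)|}{|Ay|}\le\frac{g(A)|y|}{|Ay|}.
\]
So $|\Lambda(BA)\omega|\le g(B)(|Be||\omega_1|+|\omega_2|)\le g(B)g(A)(|BAy|+|y|)/|Ay|$.
\end{proof}

The second lemma changes coordinates at an intermediate time so as to make $g$ multiplicative up to a bounded factor.

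\begin{lem}\label{lem:junction}
Let $s>0$, and let $M'$ have no singular value in $(e^{-2s},e^{2s})$. There is a matrix $L=L(M',s)$, with $\|L^{\pm1}\|\le e^s$, so that the following holds. If
\[
\|\Lambda M-\Lambda M'\|\le e^{-(d+1)s}\quad\text{and}\quad g(B)g(M)g(A)\le e^sg(BMA),
\]
then $g(BML^{-1})\,g(LA)\le15\,g(BMA)$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_d$ be orthonormal right singular vectors of $M'$, of which the first $k$ have singular values at least $e^{2s}$ and the others at most $e^{-2s}$. Let $L$ multiply $e_i$ by $e^s$ if $i\le k$, and by $e^{-s}$ if $i>k$. Let $\Pi$ be the orthogonal projection onto the line through $e_1\wedge\dots\wedge e_k$, and let $\Pi'=(\Lambda M')\Pi/g(M')$, which has rank one and norm one. Computing in this basis, and using $g(L^{-1})=e^{(d-k)s}$, we find
\[
\|e^{-ks}\Lambda L-\Pi\|\le e^{-s},\quad
\Big\|\frac{e^{ks}\Lambda(ML^{-1})}{g(M')}-\Pi'\Big\|\le2e^{-s},\quad
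\Big\|\frac{\Lambda M}{g(M')}-\Pi'\Big\|\le2e^{-s}.
\]
Put $\hat A=\Lambda A/g(A)$, $\hat B=\Lambda B/g(B)$ and $\Gamma=g(B)g(M')g(A)$. Since $\Pi'=\Pi'\Pi$ and $\Pi$ has rank one, $\|\hat B\Pi'\|\,\|\Pi\hat A\|=\|\hat B\Pi'\hat A\|$. Therefore
\[
\frac{g(BML^{-1})g(LA)}\Gamma\le\|\hat B\Pi'\hat A\|+5e^{-s}\le\frac{g(BMA)}\Gamma+7e^{-s}.
\]
Finally $g(M')\le2g(M)$, so $e^{-s}\le2g(BMA)/\Gamma$.
\end{proof}

\begin{lem}\label{lem:volume}
Let $\Omega\subset\R^d$ be an open set containing $0$, and let $F:\Omega\to\R^d$ be $C^1$, with $F(0)=0$ and $DF(0)=A$. Call $B$ \emph{admissible} if $\|\Lambda B-\Lambda A\|\le g(A)/2$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item every $DF(y)$ is admissible,
\item for all $y,z\in\Omega$ there is an admissible $B$ with $F(y)-F(z)=B(y-z)$, and
\item $E=\{y\in\Omega:|y|\le\sqrt d,\ |F(y)|\le\sqrt d\}$ is compact.
\end{enumerate}
Then $\Leb(E)\asymp1/g(A)$.
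\end{lem}

\begin{proof}
After orthogonal changes of coordinates, $A$ is diagonal and nonnegative, and exactly its first $k$ diagonal entries exceed $1$. Let
\[
\Phi(y)=(F_1(y),\dots,F_k(y),y_{k+1},\dots,y_d).
\]
If $B$ is admissible, its leading $k\times k$ minor is at least $g(A)/2$, and all its minors have modulus at most $3g(A)/2$. Up to sign, the $d\times d$ minors of the $2d\times d$ matrix $\binom IB$ are minors of $B$. By Cramer's rule, each row of $\binom IB$ is a combination of the first $k$ rows of $B$ and the last $d-k$ rows of $I$, with coefficients of modulus at most $3$. Hence
\[
\max(|y-z|,|F(y)-F(z)|)\le3d\,|\Phi(y)-\Phi(z)|\qquad(y,z\in\Omega).
\]
So $\Phi$ is injective. Its Jacobian is $\asymp g(A)$, so it is also open. Let $D$ be the open ball of radius $1/(3\sqrt d)$ about $0$. The set $\Phi(\Omega)\cap D=\Phi(E)\cap D$ is nonempty, open and closed in $D$, so $D\subset\Phi(E)$. Also $\Phi(E)$ lies in the ball of radius $2\sqrt d$. Now change variables.
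\end{proof}

We turn to the proposition. For positive integers $d$ and $K$, consider the family of observed piecewise smooth systems in dimension $d$ with
\[
\alpha=1/K,\qquad\int\rho\,d\mu\le K,\qquad \operatorname{Lip}(\psi)\le K,\qquad\mu\{d\mu/d\Leb>K\}\le\beta/3 .
\]
Every system under consideration lies in one of these families, so it suffices to show that each is $\beta$-splitting.

Write $x_t=f^tx$ and $\rho_t(x)=\sum_{j<t}\rho(x_j)$. By induction and the chain rule, for almost every $x$ the map $f^t$ is defined on the ball $|y-x|<e^{-\rho_t(x)}$, and on that ball
\begin{equation}\label{eq:iterate}
\|Df^t(y)\|\le e^{\rho_t(x)},\qquad\|Df^t(y)-Df^t(x)\|\le e^{3\rho_t(x)}|y-x|^\alpha .
\end{equation}
We discard a null set so that this holds at every point of the forward orbit.

\subsection*{Choosing the time}
Fix $\gamma$, which we may assume is less than $1$. Put
\[
\tau=\frac\gamma{10d(d+1)},\qquad\cA=\{0,2\tau,4\tau,\dots,2d\tau\}.
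\]
We will choose a small $\kappa\in(0,\tau/3)$ and then a large $m$, both depending only on $d,K,\beta,\gamma$. Define
\[
\Theta(n)=\sum_{a\in\cA}\frac1n\int\log g(e^{-an}Df^n)\,d\mu+\int(\rho-n)^+\,d\mu .
\]
By \eqref{eq:lip} and \eqref{eq:iterate}, $0\le\Theta(n)\le(d+1)^2K$. So, given an even $n_0\ge m$, there is $1\le i\le m$ with
\begin{equation}\label{eq:pigeon}
\Theta(2n_{i-1})-\Theta(2n_i)\le(d+1)^2K/m .
\end{equation}
Let $N=n_i$ and $n=2n_{i-1}=2N^{1/3}$, so that $n$ divides $N$. We show that the system is split at time $N$. Put
\[
s=\kappa N,\qquad\sigma=e^{-\tau N},\qquad r=\sigma^{4d+2},
\]
and let $w$ be the least multiple of $n$ that is at least $2s/\tau$.

The constants in $O(\cdot)$ below depend only on $d,K,\beta,\gamma$, and not on $\kappa$. We choose $\kappa$ so small that each of the finitely many quantities of the form $Ne^{O(s)}\sigma^\alpha$ below tends to $0$ as $N\to\infty$. Since $N\ge m$, we may then assume that $N$ is large. In particular $n^2\le s$ and $w\le3s/\tau\le N$.

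Define
\begin{multline*}
\Delta(x)=\sum_{a\in\cA}\Big[\sum_{j\in n\Z\cap[0,2N)}\log g\big(e^{-an}Df^n(x_j)\big)-\log g\big(e^{-2aN}Df^{2N}(x)\big)\Big]\\
+\sum_{t=0}^{2N-1}\Big[(\rho(x_t)-n)^+-(\rho(x_t)-2N)^+\Big].
\end{multline*}
Every bracket is nonnegative, and $\int\Delta\,d\mu=2N(\Theta(n)-\Theta(2N))$. Let
\[
G=\{x:\ \Delta(x)\le s,\ \ \rho_w(x_N)\le3Kw/\beta,\ \ (d\mu/d\Leb)(x)\le K\}.
\]
By \eqref{eq:pigeon} and Markov's inequality, $\mu(G)\ge1-\beta$ if $m$ is large.

Let $x\in G$. Since $s<2N-n$, we have $\rho(x_t)<2N$ for all $t<2N$, and hence $\sum_{t<2N}(\rho(x_t)-n)^+\le s$. Therefore
\begin{equation}\label{eq:rho}
\rho_n(x_j)\le n^2+s\le2s\quad(j\in n\Z\cap[0,2N)),\qquad \rho_w(x_N)=O(s).
\end{equation}
The $d+1$ intervals $(aw-2s,aw+2s)$, $a\in\cA$, are disjoint. So there is a least $a=a(x)\in\cA$ for which
\[
M(x)=e^{-aw}Df^w(x_N)
\]
has no singular value in $(e^{-2s},e^{2s})$. From now on $j$ ranges over multiples of $n$. Put $A_j=e^{-an}Df^n(x_j)$. For $I=[t,t']\subset[0,2N]$ with endpoints in $n\Z$, let $A_I=A_{t'-n}\cdots A_t$. Then
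\begin{equation}\label{eq:defect}
\prod_{t\le j<t'}g(A_j)\le e^sg(A_I).
\end{equation}
For $I=[0,2N]$ this holds because $\Delta(x)\le s$, and the general case follows because $g$ is submultiplicative.

\subsection*{The partition $\cW$}
Sort the points $x\in G$ into \emph{groups}, according to $a(x)$ and to the cube of the grid $\sigma\Z^d$ that contains $x_N$. In each group choose a point $x'$, and let $L=L(M(x'),s)$ be given by Lemma~\ref{lem:junction}. To this group we attach the coordinate changes
\[
L_0=r^{-1}\,\mathrm{Id},\qquad L_N=r^{-1}e^{-aN}L,\qquad L_{2N}=r^{-1}e^{-2aN}\,\mathrm{Id}.
\]
For the rest of the section, $I=[t,t']$ is one of $[0,N]$, $[N,2N]$, $[0,2N]$. Put
\[
D_I(y)=L_{t'}\,Df^{t'-t}(y)\,L_t^{-1}.
\]
For every $x$ in the group, \eqref{eq:lip}, \eqref{eq:iterate} and \eqref{eq:rho} give
\[
\|\Lambda M(x)-\Lambda M(x')\|\le e^{O(s)}\sigma^\alpha\le e^{-(d+1)s}.
\]
By \eqref{eq:defect}, Lemma~\ref{lem:junction} applies with $A=A_{[0,N]}$, $M=M(x)$ and $B=A_{[N+w,2N]}$. It gives
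\begin{equation}\label{eq:mult}
g\big(D_{[N,2N]}(x_N)\big)\,g\big(D_{[0,N]}(x)\big)\le15\,g\big(D_{[0,2N]}(x)\big).
\end{equation}

For $t\in\{0,N,2N\}$, the \emph{$t$-cell} of $x$ is the half-open unit lattice cube containing $L_tx_t$. Let $\cW$ partition $G$ by group and $N$-cell. With $C$ depending only on $d$,
\[
\#\cW\le C\sigma^{-d}(e^s/r)^d\le Ce^{4d(d+1)\tau N}\le e^{\gamma N}.
\]
This is Definition~\ref{def:split}\ref{split:few}.

\subsection*{Tubes}
Let $x\in G$. Given a point $y$, thought of as a position at time $t$, write $y_j=f^{j-t}y$. Define
\begin{align*}
\Omega_I(x)&=\{y:\ |y_j-x_j|<\sigma\text{ for all }j\in I\cap n\Z\},\\
E_I(x)&=\{y\in\Omega_I(x):\ |L_t(y_t-x_t)|\le\sqrt d,\ \ |L_{t'}(y_{t'}-x_{t'})|\le\sqrt d\}.
\end{align*}
Since $\sigma<e^{-2s}$, each condition in the first line guarantees that the next point $y_{j+n}$ is defined. The set $\Omega_I(x)$ is an open subset of $U$.

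\begin{lem}\label{lem:tube}
Let $x\in G$.
\begin{enumerate}[label=(\roman*)]
\item\label{tube:thin} If $y\in E_I(x)$, then $|y_j-x_j|\le\sigma/3$ for all $j\in I\cap n\Z$.
\item\label{tube:vol} For every $y\in\Omega_I(x)$, we have $|\det L_t|\Leb(E_I(x))\asymp1/g(D_I(y))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y,z\in\Omega_I(x)$, and let $B_j$ be the average of $e^{-an}Df^n$ over the segment from $z_j$ to $y_j$. We allow $y=z$. Then $y_{j+n}-z_{j+n}=e^{an}B_j(y_j-z_j)$. By \eqref{eq:lip}, \eqref{eq:iterate} and \eqref{eq:rho},
\[
\|\Lambda B_j-\Lambda A_j\|\le\delta\le\delta\,g(A_j),\qquad\text{where }\delta=e^{O(s)}\sigma^\alpha .
\]
Let $B_I=B_{t'-n}\cdots B_t$. Expanding the product and using \eqref{eq:defect}, we get
\begin{equation}\label{eq:perturb}
\|\Lambda B_I-\Lambda A_I\|\le\big((1+\delta)^{2N}-1\big)\prod_jg(A_j)\le4N\delta e^s\,g(A_I).
\end{equation}
In particular $\prod_jg(B_j)\le2\prod_jg(A_j)\le4e^sg(B_I)$.

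Take $y\in E_I(x)$ and $z=x_t$. The vectors $e^{-aj}(y_j-x_j)$ are carried to one another by the $B_j$, and they have length at most $\sqrt d\,e^sr$ when $j=t$ or $j=t'$. By Lemma~\ref{lem:middle}, all of them have length at most $8\sqrt d\,e^{2s}r$. Since $e^{aj}\le\sigma^{-4d}$, we obtain $|y_j-x_j|\le8\sqrt d\,e^{2s}\sigma^2\le\sigma/3$. This proves \ref{tube:thin}. The inequalities in \ref{tube:thin} define a compact subset of $\Omega_I(x)$, so $E_I(x)$ is compact.

For \ref{tube:vol}, apply Lemma~\ref{lem:volume} to $f^{t'-t}$ on $\Omega_I(x)$, in the coordinates $L_t(\,\cdot-x_t)$ and $L_{t'}(\,\cdot-x_{t'})$. In these coordinates its derivatives and increments are given by the matrices $LB_I$, $B_IL^{-1}$ or $B_I$, according to $I$. The extra factor multiplies the relative error in \eqref{eq:perturb} by at most $g(L)g(L^{-1})\le e^{2ds}$. So all of these matrices are admissible. The lemma gives the claim for $y=x_t$, and admissibility gives $g(D_I(y))\asymp g(D_I(x_t))$.
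\end{proof}

\subsection*{The partitions $\cP$ and $\cQ$}
For $x,y\in G$, write $x\sim y$ if they lie in the same element of $\cW$, have the same $0$-cell, and satisfy $|x_j-y_j|<\sigma$ for all $j\in n\Z\cap[0,N]$. In that case $y\in E_{[0,N]}(x)$, so by Lemma~\ref{lem:tube}\ref{tube:thin} these distances are at most $\sigma/3$. Hence $\sim$ is an equivalence relation. Its classes are measurable, and there are finitely many because $U$ is bounded. They form the partition $\cP$. Define $\cQ$ in the same way, using the $2N$-cell and the interval $[N,2N]$.

By \eqref{eq:iterate} and \eqref{eq:rho}, two orbits in the same class stay within $e^{2s}\sigma\le\beta/K$ of each other at all times in the relevant interval. This gives Definition~\ref{def:split}\ref{split:osc}.

Choose points $x^P\in P$ and $x^Q\in Q$, and put
\[
u(P)=\Leb\big(E_{[0,N]}(x^P)\big),\qquad v(Q)=|\det L_N|\,\Leb\big(E_{[N,2N]}(x^Q)\big).
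\]
We claim that the number of sets $E_{[0,N]}(x^P)$ containing a given point $y$ is bounded in terms of $d$. The group of $x^P$ has boundedly many possibilities, because $|x^P_N-f^Ny|<\sigma$. Given the group, so do its $0$-cell and its $N$-cell. If $x^P$ and $x^{P'}$ share all of these data and both sets contain $y$, then $x^P\sim x^{P'}$ by Lemma~\ref{lem:tube}\ref{tube:thin}, so $P=P'$. This proves the claim. The sets lie in $(0,1)^d$, so $\sum_Pu(P)$ is bounded in terms of $d$.

Similarly, for fixed $W$, the sets $L_NE_{[N,2N]}(x^Q)$ with $Q\subset W$ have bounded overlap, and they lie in one ball of radius $2\sqrt d$. So $\sum_{Q\subset W}v(Q)$ is also bounded in terms of $d$.

Finally, suppose that $x\in P\cap Q$. Then $P\cap Q\subset E_{[0,2N]}(x)$. Also $x\in\Omega_{[0,N]}(x^P)$ and $x_N\in\Omega_{[N,2N]}(x^Q)$. By Lemma~\ref{lem:tube}\ref{tube:vol} and \eqref{eq:mult},
\[
\Leb(E_{[0,2N]}(x))\asymp\frac{r^d}{g(D_{[0,2N]}(x))}\le\frac{15\,r^d}{g(D_{[0,N]}(x))\,g(D_{[N,2N]}(x_N))}\asymp u(P)v(Q).
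\]
On $G$ we have $\mu\le K\Leb$. After dividing $u$ and $v$ by a constant that depends on $d$, we obtain Definition~\ref{def:split}\ref{split:prod} with a constant that depends only on $d$ and $K$. Taking $m$ larger than this constant completes the proof of Proposition~\ref{prop:split}, and thus of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:C1}}

We build a random sequence of digits that carries infinitely many faint signals, each of which is computed by listening to the next one. Such hierarchies go back to Bramson and Kalikow \cite{BK}, and predicting a zero entropy process through noise is the theme of \cite{KKW}. The passage from digits to a $C^1$ circle map follows Quas \cite{Qu}.

By Krieger's generator theorem (see \cite{Gl}), $S^{-1}$ is isomorphic to the shift of a stationary process $Y$ with values $\pm1$ and zero entropy. Given digits $Z_t\in\{0,1,2,3\}$, $t\in\Z$, put
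\[
X_t=\sum_{j\ge1}4^{-j}Z_{t-j},\qquad U_t=\min(Z_t,2).
\]
Let $B:\{\pm1\}\times[0,1]\to[-\frac12,\frac12]$ be continuous. A \emph{$B$-chain} is a stationary process $(Y,Z)$ in which, given all of $Y$ and $Z_{<t}$, the digit $Z_t$ equals $0,1,2,3$ with probabilities
\begin{equation}\label{eq:digits}
\frac14,\qquad\frac14,\qquad\frac{1+B(Y_t,X_t)}4,\qquad\frac{1-B(Y_t,X_t)}4 .
\end{equation}
These probabilities are continuous in $(Y,Z)$. So a $B$-chain exists, by the Krylov--Bogolyubov argument, and if $B_n\to B$ uniformly, then any weak limit of $B_n$-chains is a $B$-chain. In every $B$-chain the $U_t$ are independent of each other and of $Y$, and each word of $n$ digits has probability between $8^{-n}$ and $(3/8)^n$.

Say that \emph{gate $k$ is open} at time $t$ if $(U_{t-k},\dots,U_{t-1})=(1,0,\dots,0)$. In that case $X_t\in I_k=[4^{-k},2\cdot4^{-k}]$. Let $O^k_t=Z_t$ if gate $k$ is open at time $t$, and let $O^k_t=U_t$ otherwise. If $B(y,x)=y/(2k)$ for $x\in I_k$, then the law of $(Y,O^k)$ does not depend on the other values of $B$. Call this law $\Pi_k$.

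\begin{lem}\label{lem:predict}
Under $\Pi_k$, the variable $Y_0$ is almost surely a function of $O^k_{<0}$.
\end{lem}

\begin{proof}
Write $O=O^k$. Pinsker's formula (see \cite{Gl}) states that $h(O,Y)=h(Y)+H(O_0\mid O_{<0},Y)$. Since $h(Y)=0$ and $h(O)\le h(O,Y)$, we get $H(O_0\mid O_{<0})=H(O_0\mid O_{<0},Y)$. By the chain rule, $(O_0,\dots,O_k)$ is independent of $Y$ given $O_{<0}$. Given $O_{<0}$ and $Y$, it equals $(1,0,\dots,0,2)$ with probability $4^{-k-1}(1+Y_k/(2k))$. So $Y_k$ is a function of $O_{<0}$, and the lemma follows by stationarity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C1}]
Let $\delta_1=1$. Given $\delta_k$, Lemma~\ref{lem:predict} provides $w_k\ge1$ and a function $F_k$ of $(O^{k+1}_t)_{-w_k\le t<0}$, with values $\pm1$, so that $\Pi_{k+1}(F_k\ne Y_0)\le\delta_k/3$. Put $\delta_{k+1}=\delta_k/(3w_k)$. The function $F_k$ depends on finitely many digits of $X_0$. By the upper bound on the probabilities of words, there is a continuous $H_k:[0,1]\to[-1,1]$ so that $\mathbb P(H_k(X_0)\ne F_k)\le\delta_k/3$ in every $B$-chain, for every $B$.

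Choose continuous functions $\chi_k:[0,1]\to[0,1]$ with disjoint supports in $(0,1)$, so that $\chi_k=1$ on $I_k$. Define
\[
B_n(y,x)=\sum_{k<n}\frac{\chi_k(x)H_k(x)}{2k}+\frac{\chi_n(x)\,y}{2n},\qquad B(x)=\sum_{k\ge1}\frac{\chi_k(x)H_k(x)}{2k}.
\]
Then $B_n\to B$ uniformly, $B$ does not depend on $y$, and $B(0)=B(1)=0$.

In a $B_n$-chain, put $e_k=\mathbb P(H_k(X_0)\ne Y_0)$ for $k<n$, and put $e_n=0$. Fix $k<n$. Starting from $Y$ and $Z_{<-w_k}$, generate the next $w_k$ digits in two ways, using the same random numbers: once with $B_n$, and once with $y/(2k+2)$ in place of $B_n$. Both runs produce the same $U_t$, and in the second run the values of $O^{k+1}$ follow $\Pi_{k+1}$. These values agree in the two runs unless $k+1<n$ and $H_{k+1}(X_t)\ne Y_t$ at some step of the first run. So
\[
e_k\le2\delta_k/3+w_ke_{k+1},
\]
and downward induction gives $e_k\le\delta_k$ for all $k<n$.

The event $\{H_k(X_0)\ne Y_0\}$ is open. So in a weak limit of $B_n$-chains, which is a $B$-chain, it has probability at most $\delta_k$ for every $k$. By the Borel--Cantelli lemma, $Y_0$ is a function of $X_0$ in this chain. Since $X_{t-1}=4X_t\bmod1$, so is $Y_{\le0}$, and since $h(Y)=0$, so is all of $Y$. Thus $S$ is a factor of the map $x\mapsto4x\bmod1$ with the law $\nu$ of $X_0$.

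The measure $\nu$ is nonatomic and has full support, so $\Phi(x)=\nu([0,x])$ is a homeomorphism. It conjugates $x\mapsto4x$ to a circle map $f$ that preserves Lebesgue measure. Let $p_0(x),\dots,p_3(x)$ be the probabilities \eqref{eq:digits}. Stationarity gives $\nu([\frac z4,\frac{z+x}4])=\int_{[0,x]}p_z\,d\nu$. So the inverse branches of $f$ are
\[
x\mapsto\Phi(z/4)+\int_0^xp_z(\Phi^{-1}(x'))\,dx',\qquad z=0,1,2,3 .
\]
Their derivatives are continuous, lie in $[\frac18,\frac38]$, and equal $\frac14$ at both endpoints. Hence $f$ is $C^1$ and expanding.
\end{proof}

\section{Proof of Theorem \ref{thm:spectral}}

Here we use that IETs depend on finitely many parameters. We spread the spectrum of $S$ over more prime periods than these parameters can match.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Fix a test function $\phi$, a Lipschitz function $\psi:[0,1]\to[-1,1]$, a permutation of $d$ letters, and $\epsilon>0$. Let $T$ range over the IETs with this permutation. Let $\sigma_S$ be the spectral measure of $\phi$ under $S$, and let $\sigma_T$ be that of $\psi$ under $T$, both on $\R/\Z$. We show that for all $S$ in a dense open set and all $T$, the measure $\sigma_S\wedge\sigma_T$ has mass at most $4\epsilon$. The theorem follows by intersecting over countably many choices of the data, with the functions $\psi$ spanning a dense subspace of $L^2$.

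Let $\mathcal O\subset\cX$ be open and nonempty, and take $\cD,\xi,\eta$ from Lemma~\ref{lem:open}. Let $M=\lceil20d/\epsilon\rceil$, and let $N$ be large. Constants $C$ do not depend on $N$. For each prime $p\in[N,2N]$, choose a smooth $\chi_p:\R/\Z\to[0,1]$ that equals $1$ at the points $j/p$ with $0<j<p$, is supported within $1/(10N^2)$ of them, and has fourth derivative bounded by $CN^8$. The supports are disjoint and avoid $0$.

Suppose that the length vectors of $T$ and $T'$ are within $\delta$ in the $\ell^1$ norm. If $x,Tx,\dots,T^{n-1}x$ are all farther than $2n\delta$ from the endpoints of the intervals of $T$, then $|T^nx-T'^nx|\le2n\delta$. The other $x$ have measure at most $Cn^2\delta$. So $|\hat\sigma_T(n)-\hat\sigma_{T'}(n)|\le Cn^2\delta$, and therefore
\begin{equation}\label{eq:net}
\Big|\int\chi_p\,d\sigma_T-\int\chi_p\,d\sigma_{T'}\Big|\le CN^8\delta .
\end{equation}
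Take $\delta=N^{-9}$, and fix a $\delta$-net of at most $CN^{9d}$ IETs. Call $p$ \emph{heavy} for $T'$ if $\int\chi_p\,d\sigma_{T'}>\epsilon/M$. Each $T'$ has at most $M/\epsilon$ heavy primes.

Choose primes $p_1,\dots,p_M\in[N,2N]$ independently and uniformly. By Chebyshev's estimate for the number of primes, the probability that at least $10d$ of them are heavy for one element of the net is at most $CN^{9d}(\log N/N)^{10d}$, which tends to $0$. So we can fix distinct $p_1,\dots,p_M$ for which this does not happen.

Define a stationary process $Y$ as follows. Choose $i\le M$ uniformly, sample a word $(\xi_0,\dots,\xi_{p_i-1})$, and repeat it periodically with a uniform random phase. For large $N$, Lemma~\ref{lem:open} shows that $Y$ is the $\cD$-process of some $S_1\in\mathcal O$. The measure $\sigma_{S_1}$ is the average of $M$ measures of mass at most $1$, the $i$th of which is supported on the multiples of $1/p_i$. Its atom at $0$ tends to $0$ as $N\to\infty$, by the ergodic theorem for $\xi$. So for large $N$, all $S$ near $S_1$ satisfy
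\[
\int\chi_{p_i}\,d\sigma_S<\frac2M\quad(1\le i\le M),\qquad\int\Big(1-\sum_i\chi_{p_i}\Big)\,d\sigma_S<\epsilon .
\]
Given $T$, choose $T'$ in the net within $\delta$ of it, and let $\chi$ be the sum of the $\chi_{p_i}$ for which $p_i$ is not heavy for $T'$. By \eqref{eq:net}, $\int\chi\,d\sigma_T\le\epsilon+CM/N\le2\epsilon$. Also $\int(1-\chi)\,d\sigma_S\le\epsilon+20d/M\le2\epsilon$. Since $0\le\chi\le1$, the mass of $\sigma_S\wedge\sigma_T$ is at most $4\epsilon$.
\end{proof}

\begin{rem}\label{rem:twist}
For every integer $r\ge1$ and every $S\in\cX$, some volume preserving $C^r$ diffeomorphism of a torus is not spectrally disjoint from $S$. To see this, let $\sigma$ be the spectral measure of a unit vector of mean zero, viewed on $[0,1)$, and let $\Theta_0$ be its quantile function. Being monotone, $\Theta_0$ is Lipschitz on a compact set $A$ of positive measure. Let $\mathcal C$ be a symmetric Cantor set of positive measure whose gaps at level $n$ have length comparable to $2^{-n}/n^2$. Interleaving binary addresses gives a map $\pi:\mathcal C^{r+1}\to[0,1]$ that sends Lebesgue measure to a multiple of $\lambda$ and satisfies $|\pi(x)-\pi(x')|=o(|x-x'|^r)$ uniformly. By Whitney's extension theorem, $\Theta_0\circ\pi$ extends from $\pi^{-1}A$ to a $C^r$ function $\Theta$ on $\mathbb T^{r+1}$. Under $(x,y)\mapsto(x,y+\Theta(x))$, the function $e^{2\pi iy}$ has spectral measure $\Theta_*\Leb$, which is not singular to $\sigma$.
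\end{rem}

\begin{thebibliography}{99}

\bibitem{AOW} P. Arnoux, D. Ornstein and B. Weiss, \emph{Cutting and stacking, interval exchanges and geometric models}, Israel J. Math. 50 (1985), 160--168.

\bibitem{Be} P. Berk, \emph{On disjointness of 3-IETs from mixing and lightly mixing systems}, arXiv:2610.16657.

\bibitem{BK} M. Bramson and S. Kalikow, \emph{Nonuniqueness in $g$-functions}, Israel J. Math. 84 (1993), 153--160.

\bibitem{CD} J. Chaika and D. Davis, \emph{The typical measure preserving transformation is not an interval exchange transformation}, arXiv:1812.10425.

\bibitem{dJ} A. del Junco, \emph{Disjointness of measure-preserving transformations, minimal self-joinings and category}, in Ergodic Theory and Dynamical Systems I, Progr. Math. 10, Birkh\"auser, 1981, 81--89.

\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

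\bibitem{FW} M. Foreman and B. Weiss, \emph{Measure preserving diffeomorphisms of the torus are unclassifiable}, J. Eur. Math. Soc. 24 (2022), 2605--2690.

\bibitem{Fu} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.

\bibitem{Gl} E. Glasner, \emph{Ergodic Theory via Joinings}, Math. Surveys Monogr. 101, Amer. Math. Soc., 2003.

\bibitem{KKW} S. Kalikow, Y. Katznelson and B. Weiss, \emph{Finitarily deterministic generators for zero entropy systems}, Israel J. Math. 79 (1992), 33--45.

\bibitem{KS} A. Katok and J.-M. Strelcyn, \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}, Lecture Notes in Math. 1222, Springer, 1986.

\bibitem{LT} D. Lind and J.-P. Thouvenot, \emph{Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations}, Math. Systems Theory 11 (1977/78), 275--282.

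\bibitem{OAI} OpenAI, \emph{A zero-entropy system without a smooth positive-volume model}, preprint, September 25, 2026, \url{https://github.com/openai/math}.

\bibitem{Qu} A. Quas, \emph{A $C^1$ expanding map of the circle which is not weak-mixing}, Israel J. Math. 93 (1996), 359--372.

\bibitem{Ry} V. V. Ryzhikov, \emph{Entropy invariants of generic actions}, arXiv:2007.09663; \emph{Compact families and typical entropy invariants of measure-preserving actions}, arXiv:2102.06187.

\bibitem{RT} V. V. Ryzhikov and J.-P. Thouvenot, \emph{Quasi-similarity, entropy and disjointness of ergodic systems}, arXiv:2303.09546.

\end{thebibliography}

\end{document}
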